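\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,fullpage,microtype}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\hd}[1]{\vspace{3mm}\noindent\textbf{#1}}

\begin{document}

\title{Polynomial-time shadow tomography\\ with polylogarithmically many copies}
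\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Shadow tomography asks for the acceptance probabilities of $m$ two-outcome measurements on an unknown $n$-dimensional quantum state. Polylogarithmically many copies are known to suffice, but the general protocols that achieve this take time exponential in the number of qubits. Polynomial time was known only for structured measurements, such as those of low rank, or with about $\sqrt m$ copies. We give a quantum algorithm for \emph{arbitrary} measurements, specified by circuits of size $s$, that reaches precision $\eps$ with $O(\eps^{-2}\log^{10}m\,\log\log m)$ copies in time $\tO(ms)\cdot\poly(\log n,1/\eps)$. The number of copies does not depend on the dimension, and neither bound depends on the rank.

The algorithm does not solve the semidefinite program (SDP) that underlies earlier approaches. Two new techniques take its place:
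\begin{itemize}
\item Guided measurement: we measure all observables at once while a strong Hamiltonian acts on the copies. The state may be badly disturbed, but conservation of energy keeps the outcome accurate in one direction of our choice.
\item Random-half extension: given estimates for a random half of the observables, polylogarithmically many guided measurements yield almost equally good estimates for all of them. The estimates generalize because the disturbed states stay close to a subspace whose dimension is bounded independently of $n$.
\end{itemize}
\end{abstract}

\newpage

\section{Introduction}
Shadow tomography, introduced by Aaronson~\cite{Aar18}, is a basic problem in quantum learning. We are given matrices $0\preceq E_1,\ldots,E_m\preceq I$ and copies of an unknown state $\rho$ of dimension $n$. With probability at least $1-\delta$, we must output numbers $\hat p_1,\ldots,\hat p_m$ such that
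\begin{align}\label{eq:shadow}
|\hat p_j-\Tr[E_j\rho]|\leq\eps\quad\forall\,j\in[m].
\end{align}
For a classical distribution, empirical averages solve this problem with $O(\eps^{-2}\log(m/\delta))$ samples, in time nearly linear in $m$. A quantum sample cannot be reused so freely, since measuring $E_1$ may change the statistics of $E_2$.

Aaronson showed that $\poly(\log m,\log n,1/\eps)$ copies nevertheless suffice, and his bound was improved in~\cite{AR19,BO21,COPW26}. Recently, Jeronimo, Huang, and Liu~\cite{JHL26} and Grewal, Pelecanos, Spilecki, Tang, and Wright~\cite{GPSTW26} removed the dependence on $n$, obtaining $O(\eps^{-2}\log m\log(m/\delta))$ copies. None of these protocols is efficient. The earlier ones maintain a classical description of a hypothesis state, of size at least $n$. The recent ones obtain their measurement from the minimax theorem. For general measurements with small circuits, the best copy bounds achieved in time $\poly(m,\log n)$ are $O(\sqrt m\log m/\eps^2)$, due to Sinha~\cite{Sin25}, and $O(\sqrt m/\eps^2)$, due to Chen, O'Donnell, Pelecanos, and Wright~\cite{COPW26}.

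The main route to an efficient protocol has been the SDP feasibility problem
\begin{align}\label{eq:sdp}
\text{find }\sigma\succeq0\text{ with }\Tr[\sigma]=1\text{ and }|\Tr[E_j\sigma]-\Tr[E_j\rho]|\leq\eps\quad\forall\,j\in[m].
\end{align}
When every $E_j$ has rank at most $r$, quantum SDP solvers handle it in time polynomial in $m$, $r$, $\log n$, and $1/\eps$~\cite{BKL19,vAG19}. Chia, Li, Lin, and Wang~\cite{CLLW19} gave a classical solver with running time $m\cdot\poly(\log n,r,1/\eps)$, assuming sampling access to the $E_j$ and assuming that the numbers $\Tr[E_j\rho]$ are supplied. This route is not expected to extend to arbitrary rank, because SDP feasibility with constraints given by circuits is QMA-hard.

Thus it has remained open whether general shadow tomography can be efficient in copies and in time simultaneously. Aaronson raised the question of computational efficiency in~\cite[Section~7]{Aar18}. Abbas et al.~\cite{AKH23} singled out the case of measurements with polynomial-size circuits, and showed that it is an obstacle to quantum backpropagation. We give an efficient protocol for this case.

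\subsection{Main results}
Our only assumption on the measurements is that we can perform them.

\begin{definition}[Circuit access]\label{def:access}
We have \emph{circuit access of size $s$} to $E_1,\ldots,E_m$ if, for each $j$, we are given a unitary circuit $U_j$ of at most $s$ one- and two-qubit gates with the following property. When $U_j$ is applied to $\rho$ and to ancillas in the state $\ket0$, measuring the first qubit gives $1$ with probability $\Tr[E_j\rho]$. We count the ancillas, which all the circuits may share, as part of the $n$-dimensional register.
\end{definition}

\begin{theorem}[informal; see Theorem~\ref{thm:main}]\label{thm:informal}
Given circuit access of size $s$, a quantum algorithm solves shadow tomography with probability at least $2/3$ using
\begin{align*}
O\Big(\frac{\log^{10}m\,\log\log m}{\eps^2}\Big)\text{ copies}\qquad\text{and}\qquad
\tO\Big(\frac{ms}{\eps^2}\cdot\min\Big\{m,\frac{\log^2n}{\eps^4}\Big\}\Big)\text{ time.}
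\end{align*}
\end{theorem}

Among polynomial-time algorithms, this improves the dependence of the copy bound on $m$ exponentially. Among general algorithms with polylogarithmically many copies, it improves the dependence of the running time on $n$ exponentially. In large dimension $\Omega(\eps^{-2}\log m)$ copies are necessary~\cite{Aar18}, so the copy bound is optimal up to $\polylog(m)$ factors. The running time is nearly linear in $m$, the length of the output. Our power of $\log m$ is larger than that of the inefficient protocols in~\cite{JHL26,GPSTW26}, whose results we do not use.

\begin{corollary}[informal; see Corollary~\ref{cor:poly}]
The acceptance probabilities of any $\poly(q)$ circuits of size $\poly(q)$ on an unknown $q$-qubit state can be estimated to constant precision from $\polylog(q)$ copies in time $\poly(q)$.
\end{corollary}

\subsection{Techniques}
We replace each $E_j$ by an observable $R_j$ with eigenvalues $\pm1$, and write $\theta_j=\Tr[R_j\rho]$. Most of the work goes into estimating the vector $\theta$ with small \emph{mean-square} error.

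\hd{Guided measurement.}
Suppose we want to estimate $T$ observables. We couple each one weakly to its own pointer qubit, and evolve the copies for unit time under a Hamiltonian of the form
\begin{align*}
\Gamma\sum_j\frac{\lambda_j}{\|\lambda\|_1}R_j+\kappa\sum_jZ_j\otimes R_j .
\end{align*}
Here $\lambda$ is a vector that we choose. The pointers report a noisy version of the vector $z$ of time-averaged expectation values. Since the total coupling $\kappa T$ is large, $z$ can be far from $\theta$. However, we choose $\kappa T\ll\Gamma\ll T/\log T$, and each of the two inequalities tells us something about $z$.

The first inequality and conservation of energy imply that $z-\theta$ is almost orthogonal to $\lambda$. For the second, note that the evolved state is close to the span of the products of $O(\Gamma)$ observables applied to the initial state. This span is the same for every $\lambda$, and the logarithm of its dimension is $O(\Gamma\log T)\ll T$. Both inequalities can hold with $\kappa=1/\polylog(T)$, so polylogarithmically many copies suffice to move the pointers.

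\hd{Random-half extension.}
We choose a random half $S$ of the indices and recursively obtain estimates $y$ on $S$. We then perform guided measurements on fresh copies, taking $\lambda$ to be a moving average of the discrepancies between earlier outcomes and $y$. This steers the average outcome toward $\theta$ on $S$. By the dimension bound, its error on the other half is almost the same.

There are $\log m$ levels of recursion, so losing a constant factor at each level would be fatal. We show that the error of $y$ is passed on with coefficient one.

\hd{Nearly linear time.}
The recursion takes time quadratic in $m$. When $m\gg\log n$, we run it on only $O(\log n)$ random observables, and build a Hamiltonian $H$ that penalizes disagreement with the resulting estimates. Every state of low energy is then accurate on most observables. An SDP solver based on matrix multiplicative weights would look for such a state by computing a Gibbs state. We already hold one, namely a few copies of $\rho$, and only need to keep its energy low while we measure it. Any channel that \emph{fixes} the Gibbs state of $H$ does this. We never prepare the Gibbs state, and we need no bound on a mixing time.

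\hd{From most observables to all.}
To locate the remaining errors, we hash the indices into buckets. For each bucket we form observables that spell out the index of an error in that bucket. Estimating most of these new observables locates most of the errors, and $O(\log m)$ rounds remove them all.

\subsection{Related work}
Efficient protocols with few copies were known for several structured families. Besides the low-rank SDP solvers~\cite{BKL19,vAG19,CLLW19,CGL20}, these include classical shadows for local observables~\cite{HKP20} and protocols for local fermionic observables~\cite{KGKB25}. Chen and Gily\'en~\cite{CG26} handle general observables when $\rho$ is the Gibbs state of a known Hamiltonian. The idea of measuring with a channel that fixes a Gibbs state appears in their work. In Section~\ref{sec:gibbs} we apply it to a state that need not be thermal, using the Lindbladian of Chen, Kastoryano, and Gily\'en~\cite{CKG23}.

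Two stronger goals appear to be out of reach. There is evidence against running time $\polylog(m,n)$, even with implicit output~\cite{Aar18,Kre21}. Also, if the measurements are chosen adaptively and one-way functions exist, then efficient algorithms need $\Omega(\sqrt m)$ samples even for classical distributions~\cite{SU15}. Our algorithm passes $\sqrt m$ by using the whole list of measurements in advance.

Several of our ingredients have precedents. Weak couplings to pointers are used in~\cite{Sin25,COPW26}, and many pointers are used at once in~\cite{HWM22}, where a circuit preparing the state is available. Protective measurement~\cite{AAV93} uses a strong Hamiltonian to keep an eigenstate intact. State repair~\cite{CMSZ21} restores one acceptance probability while letting the state change. Generalization from random measurements is due to Aaronson~\cite{Aar07}, and we use the Rademacher form of the argument, as in~\cite{CHY16}. Our steering rule is in the spirit of Blackwell approachability~\cite{Bla56}, and recursion on a random half is familiar from matrix sampling~\cite{CLM15}. Hashing combined with error-correcting codes comes from sparse recovery~\cite{GLPS12}. Geometric refinement of the precision is also used in~\cite{JHL26}.

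\subsection{Open questions}
\begin{itemize}
\item Can a polynomial-time algorithm match the $O(\eps^{-2}\log^2m)$ copies of~\cite{JHL26,GPSTW26}? We have not optimized our exponents or constants.
\item Our measurements act jointly on $\polylog(m)/\eps^2$ copies. For which families of observables can this be reduced to a constant number, as in~\cite{KGKB25}?
\end{itemize}

\hd{Organization.}
Section~\ref{sec:prelim} fixes notation and lists standard tools. Sections~\ref{sec:guided} and~\ref{sec:extension} present the two techniques, and Section~\ref{sec:gibbs} reduces the running time. Section~\ref{sec:signs} removes the remaining errors, and Section~\ref{sec:proof} proves the main theorem. The four main lemmas are proved in the appendices.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notations}
For an index set $S$, we use the normalized inner product $\langle x,y\rangle_S=|S|^{-1}\sum_{j\in S}x_jy_j$ and its norm $\|x\|_S$. The norm $\|x\|_1=\sum_j|x_j|$ is not normalized. For matrices, $\|\cdot\|$ is the spectral norm. A \emph{random half} of a set of even size is obtained by splitting the set into pairs in a fixed way and keeping one element of each pair, uniformly and independently.

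Time counts one- and two-qubit gates and classical operations. Logarithms in asymptotic bounds are taken to be at least $1$, and $\tO$ hides polylogarithmic factors in $m$, $s$, $\log n$, and the inverses of the error parameters.

\subsection{Reflections}
A \emph{reflection} is a Hermitian unitary. In the setting of Definition~\ref{def:access}, absorb the ancillas into $\rho$ and put $R_j=U_j^\dag\big((2\proj1-I)\otimes I\big)U_j$. This is a reflection, and
\begin{align*}
\theta_j:=\Tr[R_j\rho]=2\Tr[E_j\rho]-1 .
\end{align*}
An \emph{$(m,n,s)$-instance} consists of an $n$-dimensional state and $m$ reflections, each with a circuit of size $O(s)$. These circuits may use work qubits that are always returned to $\ket0$, and such qubits do not count toward $n$. On $N$ copies we write $\bar R_j=\frac1N\sum_{a=1}^NR_j^{(a)}$. Measuring $\bar R_j$ on $\rho^{\otimes N}$ gives an average of $N$ independent signs with mean $\theta_j$. By Hoeffding's inequality, for $x\geq0$,
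\begin{align}\label{eq:hoeffding}
\Pr[\bar R_j\geq\theta_j+x]\leq e^{-Nx^2/2}\qquad\text{and}\qquad\Pr[\bar R_j\leq\theta_j-x]\leq e^{-Nx^2/2}.
\end{align}
We can compare $\bar R_j$ with a threshold coherently with $\tO(Ns)$ gates: compute the $N$ signs into work qubits, add them, compare, and uncompute.

\subsection{Standard tools}
\begin{claim}[Hamiltonian simulation~\cite{BCC15}]\label{claim:sim}
Let $K=\sum_{a=1}^Ac_aV_a$ be Hermitian, where each $V_a$ is a unitary with a circuit of size $O(s)$ and $\sum_a|c_a|\leq\Lambda$. Then controlled-$e^{-iK}$ can be implemented in time $\tO((1+\Lambda)As)$, with polylogarithmic dependence on the inverse error.
\end{claim}

We analyze simulated evolutions as if they were exact. At polylogarithmic cost, the total variation error that they cause can be made any inverse polynomial. All our estimates lie in $[-1,1]$, so this error can be absorbed into the stated bounds.

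\begin{claim}[Rademacher bounds]\label{claim:rad}
Let $\varepsilon_1,\ldots,\varepsilon_t$ be independent uniform signs.
\begin{enumerate}
\item \emph{\cite[Theorem 4.6.1]{Tro15}} If $G_1,\ldots,G_t$ are Hermitian $D\times D$ matrices of norm at most $c$, then $\E\,\lambda_{\max}(\sum_i\varepsilon_iG_i)\leq c\sqrt{2t\ln D}$.
\item \emph{\cite[Lemma 26.9]{SB14}} If $\mathcal A\subseteq[-1,1]^t$ and each $\phi_i$ is $c$-Lipschitz on $[-1,1]$, then $\E\sup_{x\in\mathcal A}\sum_i\varepsilon_i\phi_i(x_i)\leq c\,\E\sup_{x\in\mathcal A}\sum_i\varepsilon_ix_i$.
\end{enumerate}
\end{claim}

\begin{claim}[Quantum union bound~\cite{Gao15}]\label{claim:gao}
If projectors $\Pi_1,\ldots,\Pi_t$ are measured in sequence on a state $\omega$, then all of them accept with probability at least $1-4\sum_i(1-\Tr[\Pi_i\omega])$.
\end{claim}

\section{The main algorithm}
In Sections~\ref{sec:guided} and~\ref{sec:extension}, we take $m$ to be a power of two and put $L=1+\log_2m$. We also fix a parameter $\gamma$ such that $1/\gamma\geq16$ is an integer.

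\subsection{Guided measurement}\label{sec:guided}
Algorithm~\ref{alg:guided} returns a number for every index in a set $J$. We write $Y_j$ and $Z_j$ for the Pauli operators on the $j$th pointer.

\begin{algorithm}[ht]
\KwIn{A set $J\subseteq[m]$ of even size $T\geq L/\gamma^3$; a vector $\lambda\in\R^J$.}
Set $k=L/\gamma^2$, $\kappa=\gamma^{5/2}/L$, and $\Gamma=\gamma^2T/L$\;
Let $H_\lambda=\sum_{j\in J}\lambda_jR_j/\|\lambda\|_1$, or $H_\lambda=0$ if $\lambda=0$\;
Prepare one pointer qubit in the state $(\ket0+\ket1)/\sqrt2$ for each $j\in J$\;
For each of $k$ fresh copies of $\rho$, apply $\exp\big(-i\big(\Gamma\,I\otimes H_\lambda+\kappa\sum_{j\in J}Z_j\otimes R_j\big)\big)$ to the pointers and that copy\;
Measure every $Y_j$, and output the outcome divided by $2\sqrt\gamma$ as $Q_j$\;
\caption{Guided measurement.}\label{alg:guided}
\end{algorithm}

\begin{lemma}\label{lem:guided}
Algorithm~\ref{alg:guided} uses $L/\gamma^2$ copies and time $\tO(T^2s)$. There is a convex set $\mathcal C\subseteq[-1,1]^J$, which does not depend on $\lambda$, such that the following hold.
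\begin{enumerate}
\item For every $\lambda$, we have $\big|\sum_{j\in J}\lambda_j(\E Q_j-\theta_j)\big|\leq3\sqrt\gamma\,\|\lambda\|_1$.
\item For every $\lambda$, there is $c\in\mathcal C$ with $|\E Q_j-c_j|\leq2\gamma$ for all $j\in J$.
\item If $S$ is a random half of $J$, then $\E_S\sup_{c\in\mathcal C}\big(\|c-\theta\|_J^2-\|c-\theta\|_S^2\big)\leq28\gamma$.
\end{enumerate}
\end{lemma}

The set $\mathcal C$ depends on $\rho$ and is used only in the analysis. The proof is in Appendix~\ref{app:guided}.

\subsection{Random-half extension}\label{sec:extension}
Algorithm~\ref{alg:estimate} uses the estimates on a random half of $J$ to choose the directions $\lambda$.

\begin{algorithm}[ht]
\KwIn{A set $J\subseteq[m]$ whose size is a power of two.}
\If{$|J|<L/\gamma^3$}{Measure each $R_j$, $j\in J$, on $1/\gamma$ fresh copies and return the averages\;}
Draw a random half $S$ of $J$ and let $y=\textsc{Estimate}(S)$\;
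Set $h=\gamma^2$, $M=\gamma^{-3}$, and $\lambda_1=0\in\R^S$\;
\For{$u=1,\ldots,M$}{
Run Algorithm~\ref{alg:guided} on $J$ and $\lambda_u$, extended by zeros, to obtain $Q_u\in\R^J$\;
Set $\lambda_{u+1}=(1-h)\lambda_u+h\,(Q_u|_S-y)$\;}
Return $\bar Q=\frac1M\sum_uQ_u$ with each coordinate clipped to $[-1,1]$\;
\caption{$\textsc{Estimate}(J)$.}\label{alg:estimate}
\end{algorithm}

\begin{lemma}\label{lem:extension}
If $|J|\geq L/\gamma^3$, then the output $\hat\theta$ of Algorithm~\ref{alg:estimate} satisfies
\begin{align*}
\E\|\hat\theta-\theta\|_J^2\leq\E\|y-\theta\|_S^2+70\gamma .
\end{align*}
\end{lemma}

The proof is in Appendix~\ref{app:extension}. Iterating the lemma gives an efficient mean-square estimator.

\begin{theorem}\label{thm:mse}
For every $(m,n,s)$-instance and $\eta\in(0,1)$, one can compute $\hat\theta\in[-1,1]^m$ with $\E\|\hat\theta-\theta\|_{[m]}^2\leq\eta$ using $O(\eta^{-5}\log^7m)$ copies and time $\tO(m^2s)\cdot\poly(1/\eta)$.
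\end{theorem}

\begin{proof}
Pad the list with identity operators until its length is a power of two. Restricting back to the original indices at most doubles the mean-square error. Run Algorithm~\ref{alg:estimate} on the padded list with $1/\gamma=\lceil140L/\eta\rceil$. The base case has mean-square error at most $\gamma$, and there are at most $L-1$ levels above it. By Lemma~\ref{lem:extension} and induction, the error on the padded list is at most $70\gamma L\leq\eta/2$.

The base case uses at most $L\gamma^{-4}$ copies, and every other level uses $ML\gamma^{-2}=L\gamma^{-5}$. The total is at most $L^2\gamma^{-5}=O(\eta^{-5}L^7)$. There are at most $LM$ calls to Algorithm~\ref{alg:guided}, which gives the time bound.
\end{proof}

\subsection{Measurements that fix a Gibbs state}\label{sec:gibbs}
Theorem~\ref{thm:mse} is already enough for a polynomial running time. The next lemma makes the dependence on $m$ nearly linear.

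\begin{lemma}\label{lem:gibbs}
Fix a constant $\eta\in(0,1)$. For every $(m,n,s)$-instance, one can compute $\hat\theta\in[-1,1]^m$ with $\E\|\hat\theta-\theta\|_{[m]}^2\leq\eta$ using $O(\log^7m)$ copies and time $\tO(ms\log^2n)$.
\end{lemma}

The algorithm and its analysis are in Appendix~\ref{app:gibbs}. From now on we use whichever estimator is faster, and we write
\begin{align*}
\mathcal T(m,n,s)=ms\cdot\min\{m,\log^2n\}.
\end{align*}

\subsection{Correcting the remaining errors}\label{sec:signs}
It is convenient to pass from values to signs. We call a sign $b_j\in\{\pm1\}$ \emph{wrong} if $b_j\theta_j\leq-1/4$.

\begin{corollary}\label{cor:most}
Fix a constant $\alpha\in(0,1)$. For every $(m,n,s)$-instance, using $O(\log^7m\log(1/\delta))$ copies and time $\tO(\mathcal T(m,n,s))$, one can compute signs $b_1,\ldots,b_m$ such that, with probability at least $1-\delta$, at most $\alpha m$ of them are wrong.
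\end{corollary}

\begin{proof}
Take the signs of an estimate with mean-square error $\eta=\alpha/512$. A wrong sign means that the estimate is off by at least $1/4$, so the expected number of wrong signs is at most $\alpha m/32$. Call a run good if it has at most $\alpha m/4$ wrong signs. By Markov's inequality, a run is good with probability at least $7/8$.

Take the coordinatewise majority of an odd number $O(\log(1/\delta))$ of independent runs. With probability at least $1-\delta$, at least three quarters of the runs are good. In that case, if the majority is wrong at $j$, then at least a quarter of all runs are both good and wrong at $j$. By double counting, there are at most $\alpha m$ such $j$.
\end{proof}

\begin{lemma}\label{lem:signs}
For every $(m,n,s)$-instance, using $O(\log^{10}m\,\log(\delta^{-1}\log m))$ copies and time $\tO(\mathcal T(m,n,s))$, one can compute signs such that, with probability at least $1-\delta$, we have $b_j\theta_j>-1/2$ for \emph{all} $j\in[m]$.
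\end{lemma}

The proof is in Appendix~\ref{app:signs}.

\subsection{Proof of the main algorithm}\label{sec:proof}

\begin{theorem}\label{thm:main}
Let $\eps,\delta\in(0,1/2)$. Given circuit access of size $s$ to $E_1,\ldots,E_m$ and copies of an $n$-dimensional state $\rho$, Algorithm~\ref{alg:main} outputs numbers satisfying~\eqref{eq:shadow} with probability at least $1-\delta$. It uses
\begin{align*}
O\Big(\frac{\log^{10}m}{\eps^2}\log\frac{\log m}{\delta}\Big)\text{ copies}\qquad\text{and}\qquad
\tO\Big(\frac{ms}{\eps^2}\cdot\min\Big\{m,\frac{\log^2n}{\eps^4}\Big\}\Big)\text{ time.}
\end{align*}
\end{theorem}

\begin{algorithm}[ht]
Set $x_j=0$ for all $j$. Put $\eps_i=(3/4)^i$, and let $i^*$ be the least $i$ with $\eps_i\leq\eps$\;
\For{$i=0,\ldots,i^*-1$}{
On $N_i=\lceil16/\eps_i^2\rceil$ copies, let $R_j'$ be the reflection that equals $+1$ where $\bar R_j\geq x_j$ and $-1$ elsewhere\;
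Apply Lemma~\ref{lem:signs} to $R_1',\ldots,R_m'$ and $\rho^{\otimes N_i}$, with failure probability $2^{i-i^*}\delta$, to obtain signs $b_j$\;
Set $x_j\leftarrow x_j+b_j\eps_i/4$ for all $j$\;}
Output $\hat p_j=(1+x_j)/2$ for all $j$\;
\caption{Efficient shadow tomography.}\label{alg:main}
\end{algorithm}

\begin{proof}
\textbf{Correctness:} With probability at least $1-\delta$, every call to Lemma~\ref{lem:signs} succeeds. We show that in this case $|x_j-\theta_j|\leq\eps_i$ after $i$ stages. This is clear for $i=0$.

Suppose it holds for $i$, and suppose the next stage returns $b_j=+1$. If $\theta_j\leq x_j-\eps_i/2$, then by~\eqref{eq:hoeffding} the observable $R_j'$ takes the value $+1$ with probability at most $e^{-2}<1/4$. Its expectation would be below $-1/2$, contradicting the guarantee on $b_j$. Hence $\theta_j\in[x_j-\eps_i/2,\,x_j+\eps_i]$. This interval has center $x_j+\eps_i/4$ and radius $\eps_{i+1}$. The case $b_j=-1$ is symmetric.

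\hd{Copy complexity:} The number of copies is
\begin{align*}
\sum_{i<i^*}N_i\cdot O\big(\log^{10}m\,(\log(\delta^{-1}\log m)+i^*-i)\big).
\end{align*}
Since $N_i=O(\eps^{-2}(9/16)^{i^*-i})$, this sum is within the stated bound.

\hd{Time complexity:} Stage $i$ solves an $(m,n^{N_i},\tO(N_is))$-instance, which takes time $\tO(N_ims\cdot\min\{m,N_i^2\log^2n\})$. There are $O(\log(1/\eps))$ stages, and $N_i=O(\eps^{-2})$.
\end{proof}

\begin{remark}
The algorithm acts on the copies only through controlled applications of the $R_j$, so it also works when these are black boxes. It does not produce a solution $\sigma$ of~\eqref{eq:sdp}. It does produce the right-hand sides of that SDP, which the classical low-rank solver of~\cite{CLLW19} takes as input.
\end{remark}

\hd{Application to polynomial-time observables.}
Taking $m,s,\log n\leq\poly(q)$ in Theorem~\ref{thm:main} settles the case considered in~\cite{AKH23}.

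\begin{corollary}\label{cor:poly}
Given $\poly(q)$ circuits of size $\poly(q)$ and copies of a $q$-qubit state, all acceptance probabilities can be estimated to precision $\eps$, with probability $1-1/\poly(q)$, using $O(\eps^{-2}\log^{11}q)$ copies and time $\poly(q,1/\eps)$.
\end{corollary}

\appendix

\section{Proof of Lemma~\ref{lem:guided}}\label{app:guided}
The parameters satisfy
\begin{align}\label{eq:params}
k\kappa=\sqrt\gamma,\qquad\kappa T=\sqrt\gamma\,\Gamma,\qquad k\Gamma=T,\qquad\Gamma\geq1/\gamma .
\end{align}
The Hamiltonian in Algorithm~\ref{alg:guided} is a combination of at most $2T$ unitaries, with coefficients of total magnitude at most $2\Gamma$. By Claim~\ref{claim:sim}, the $k$ evolutions take time $\tO(k\Gamma Ts)=\tO(T^2s)$.

Fix a purification $\psi$ of $\rho$, and let each $R_j$ act trivially on the purifying system. For $p\in\{\pm1\}^J$ and $\tau\in[0,1]$, define
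\begin{align*}
K_p=\Gamma H_\lambda+\kappa\sum_{j\in J}p_jR_j,\qquad\psi_{p,\tau}=e^{-i\tau K_p}\psi,\qquad z_j=\E_{p,\tau}\bra{\psi_{p,\tau}}R_j\ket{\psi_{p,\tau}},
\end{align*}
where $p$ and $\tau$ are uniform. Label the computational basis of the pointers by the eigenvalues $p_j$ of the $Z_j$. The state before the final measurement is then $2^{-T/2}\sum_p\ket p\otimes\psi_{p,1}^{\otimes k}$.

\begin{claim}\label{claim:pointer}
For every $j\in J$, we have $|\E Q_j-z_j|\leq\gamma$.
\end{claim}

\begin{proof}
Tracing out the other pointers makes the signs $p_{j'}$, $j'\neq j$, uniformly random. Fix these signs, and write $K_\pm$ and $\psi_{\pm,\tau}$ for the two cases $p_j=\pm1$. The conditional expectation of $Y_j$ is $\mathrm{Im}(w^k)$, where $w=\langle\psi_{+,1}|\psi_{-,1}\rangle$.

Since $K_+-K_-=2\kappa R_j$, differentiating $e^{i\tau K_+}e^{-i\tau K_-}$ gives
\begin{align*}
\|\psi_{+,\tau}-\psi_{-,\tau}\|\leq2\kappa\tau\qquad\text{and}\qquad w=1+2i\kappa\int_0^1\bra{\psi_{+,\tau}}R_j\ket{\psi_{-,\tau}}\,d\tau .
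\end{align*}
Let $\zeta=\frac12\sum_\pm\int_0^1\bra{\psi_{\pm,\tau}}R_j\ket{\psi_{\pm,\tau}}\,d\tau\in[-1,1]$. Then $|w-1-2i\kappa\zeta|\leq2\kappa^2$, and so $|w-e^{2i\kappa\zeta}|\leq4\kappa^2$. As $|w|\leq1$, it follows that
\begin{align*}
|w^k-e^{2i\sqrt\gamma\,\zeta}|\leq4k\kappa^2=4\sqrt\gamma\,\kappa .
\end{align*}
Using $|\sin x-x|\leq|x|^3/6$ and $\kappa\leq\gamma/64$, we obtain
\begin{align*}
\Big|\frac{\mathrm{Im}(w^k)}{2\sqrt\gamma}-\zeta\Big|\leq2\kappa+\frac{2\gamma}{3}\leq\gamma .
\end{align*}
The average of $\zeta$ over the other signs is $z_j$.
\end{proof}

\hd{Statement 1.}
The states $\psi_{p,\tau}$ and $\psi$ have the same expectation of $K_p$. Since $\|K_p-\Gamma H_\lambda\|\leq\kappa T$, their expectations of $H_\lambda$ differ by at most $2\kappa T/\Gamma=2\sqrt\gamma$. Averaging gives $|\sum_j\lambda_j(z_j-\theta_j)|\leq2\sqrt\gamma\,\|\lambda\|_1$. The statement now follows from Claim~\ref{claim:pointer}.

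\hd{Statement 2.}
Let $\ell=\lceil11\Gamma\rceil\leq12\Gamma$, and define
\begin{align*}
\mathcal K&=\mathrm{span}\{R_{j_1}\cdots R_{j_a}\psi:\ 0\leq a\leq\ell,\ j_1,\ldots,j_a\in J\},\\
\mathcal C&=\{(\Tr[R_j\omega])_{j\in J}:\ \omega\text{ is a state supported on }\mathcal K\}.
\end{align*}
The set $\mathcal C$ is convex and does not depend on $\lambda$. Moreover,
\begin{align}\label{eq:dim}
\ln\dim\mathcal K\leq\ell\ln(T+1)\leq12\Gamma L=12\gamma^2T .
\end{align}
The degree-$\ell$ Taylor polynomial of $e^{-i\tau K_p}$ maps $\psi$ into $\mathcal K$. Since $K_p$ is Hermitian and $\|K_p\|\leq2\Gamma$, the remainder has norm at most
\begin{align*}
\frac{(2\Gamma)^{\ell+1}}{(\ell+1)!}\leq\Big(\frac{2e\Gamma}{\ell+1}\Big)^{\ell+1}\leq2^{-11\Gamma}\leq\frac\gamma4,
\end{align*}
where the last step uses~\eqref{eq:params}. Thus $\psi_{p,\tau}$ is within $\gamma/2$ of a unit vector in $\mathcal K$, and the expectations of each $R_j$ in these two vectors differ by at most $\gamma$. Averaging over $p$ and $\tau$ gives $c\in\mathcal C$ with $|z_j-c_j|\leq\gamma$ for all $j$. Claim~\ref{claim:pointer} finishes the proof.

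\hd{Statement 3.}
Let the pairs be $(a_i,a_i')$ for $i\leq T/2$. Put $\varepsilon_i=+1$ if $S$ contains $a_i'$, and $\varepsilon_i=-1$ otherwise. Then
\begin{align*}
\|c-\theta\|_J^2-\|c-\theta\|_S^2=\frac1T\sum_i\varepsilon_i(c_{a_i}-\theta_{a_i})^2+\frac1T\sum_i(-\varepsilon_i)(c_{a_i'}-\theta_{a_i'})^2 .
\end{align*}
The function $x\mapsto(x-\theta_j)^2$ is $4$-Lipschitz on $[-1,1]$. Let $\tilde R_j$ be the compression of $R_j$ to $\mathcal K$. By both parts of Claim~\ref{claim:rad},
\begin{align*}
\E\sup_{c\in\mathcal C}\sum_i\varepsilon_i(c_{a_i}-\theta_{a_i})^2
\leq4\,\E\sup_{c\in\mathcal C}\sum_i\varepsilon_ic_{a_i}
=4\,\E\,\lambda_{\max}\Big(\sum_i\varepsilon_i\tilde R_{a_i}\Big)
\leq4\sqrt{T\ln\dim\mathcal K}.
\end{align*}
The second sum obeys the same bound. By~\eqref{eq:dim}, the expected supremum in Statement~3 is at most $8\sqrt{12}\,\gamma\leq28\gamma$. \qed

\section{Proof of Lemma~\ref{lem:extension}}\label{app:extension}
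Clipping cannot increase the error, so it suffices to consider $\bar Q$. We first bound its error on $S$ and then transfer the bound to $J$.

\begin{claim}\label{claim:steer}
Conditioned on any $S$ and any $y\in[-1,1]^S$, we have $\E\|\bar Q-\theta\|_S^2\leq\|y-\theta\|_S^2+16\gamma$.
\end{claim}

\begin{proof}
In this proof all vectors, norms, and inner products are taken on $S$. Put $v=\theta-y$ and $d_u=Q_u-\theta$, so that
\begin{align}\label{eq:update}
\lambda_{u+1}=(1-h)\lambda_u+h(d_u+v).
\end{align}
Each coordinate of $d_u+v=Q_u-y$ has magnitude at most $1/(2\sqrt\gamma)+1\leq1/\sqrt\gamma$. Take squared norms in~\eqref{eq:update}. Since $1-(1-h)^2\geq2h(1-h)$ and $h/(\gamma(1-h))\leq2\gamma$,
\begin{align*}
\frac{\|\lambda_{u+1}\|^2-\|\lambda_u\|^2}{h(1-h)}
&\leq-2\|\lambda_u\|^2+2\langle\lambda_u,v\rangle+2\langle\lambda_u,d_u\rangle+2\gamma\\
&=\|v\|^2-\|\lambda_u-v\|^2+\big(2\langle\lambda_u,d_u\rangle-\|\lambda_u\|^2\big)+2\gamma .
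\end{align*}
Round $u$ uses fresh copies. Conditioned on the earlier rounds, Statement~1 of Lemma~\ref{lem:guided} therefore bounds the mean of $\langle\lambda_u,d_u\rangle$ by $3\sqrt\gamma\,\|\lambda_u\|_1/|S|\leq3\sqrt\gamma\,\|\lambda_u\|$. The term in parentheses has conditional mean at most $6\sqrt\gamma\,\|\lambda_u\|-\|\lambda_u\|^2\leq9\gamma$.

Take expectations and average over $u$. Put $\bar\lambda=\frac1M\sum_{u\leq M}\lambda_u$. Using $\lambda_1=0$, $1/(hM)=\gamma$, and convexity of the squared norm, we get
\begin{align}\label{eq:potential}
\E\|\bar\lambda-v\|^2+\gamma\,\E\|\lambda_{M+1}\|^2\leq\|v\|^2+11\gamma .
\end{align}
On the other hand, summing~\eqref{eq:update} over $u$ gives $\bar Q-\theta=(\bar\lambda-v)+\gamma\lambda_{M+1}$. By the Cauchy--Schwarz inequality, $\|a+\gamma b\|^2\leq(1+\gamma)(\|a\|^2+\gamma\|b\|^2)$ for all vectors $a,b$. Together with~\eqref{eq:potential}, this yields
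\begin{align*}
\E\|\bar Q-\theta\|^2\leq(1+\gamma)(\|v\|^2+11\gamma)\leq\|v\|^2+16\gamma,
\end{align*}
because $\|v\|^2\leq4$ and $\gamma\leq1/16$.
\end{proof}

Keep $S$ and $y$ fixed. By Statement~2 of Lemma~\ref{lem:guided}, the mean of $Q_u$ given the earlier rounds is within $2\gamma$, in every coordinate, of some $c_u\in\mathcal C$. By convexity, $\bar c=\frac1M\sum_uc_u$ lies in $\mathcal C$.

Each coordinate of $\nu=\bar Q-\bar c$ is the sum of two terms. One has magnitude at most $2\gamma$. The other is an average of $M$ martingale differences, each with second moment at most $1/(4\gamma)$, so its second moment is at most $\gamma^2/4$. Hence $\E\nu_j^2\leq9\gamma^2$, and for every $j\in J$,
\begin{align}\label{eq:transfer}
\E\big|(\bar Q_j-\theta_j)^2-(\bar c_j-\theta_j)^2\big|\leq\E\big[4|\nu_j|+\nu_j^2\big]\leq13\gamma .
\end{align}

Now average over $S$ and $y$ as well. The point $\bar c$ depends on $S$, but the set $\mathcal C$ does not, so Statement~3 of Lemma~\ref{lem:guided} applies. Using~\eqref{eq:transfer}, Statement~3, \eqref{eq:transfer} again, and Claim~\ref{claim:steer}, we conclude that
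\begin{align*}
\E\|\bar Q-\theta\|_J^2&\leq\E\|\bar c-\theta\|_J^2+13\gamma\leq\E\|\bar c-\theta\|_S^2+41\gamma\\
&\leq\E\|\bar Q-\theta\|_S^2+54\gamma\leq\E\|y-\theta\|_S^2+70\gamma .
\end{align*}
This proves the lemma. \qed

\section{Proof of Lemma~\ref{lem:gibbs}}\label{app:gibbs}
We use the following result, specialized to one Hermitian jump operator.

\begin{claim}[{\cite[Theorems I.1 and I.2]{CKG23}}]\label{claim:ckg}
Let $H$ and $A$ be Hermitian with $\|A\|\leq1$, and let $\beta>0$. Write $A(x)=e^{iHx}Ae^{-iHx}$, and put
\begin{align*}
f(x)=\frac{e^{-x^2/\beta^2}}{\sqrt{\beta\sqrt{\pi/2}}},\qquad g(\nu)=e^{-(\beta\nu+1)^2/2},\qquad\hat A(\nu)=\frac1{\sqrt{2\pi}}\int A(x)e^{-i\nu x}f(x)\,dx .
\end{align*}
There are fixed functions $b_1,b_2$ of $L^1$ norm at most $1$ such that
\begin{align*}
C_A=\iint b_1(x)b_2(x')\,A(\beta(x'-x))\,A(-\beta(x'+x))\,dx'\,dx
\end{align*}
is Hermitian and the Lindbladian
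\begin{align*}
\mathcal L_A[\omega]=-i[C_A,\omega]+\int g(\nu)\Big(\hat A(\nu)\omega\hat A(\nu)^\dag-\tfrac12\{\hat A(\nu)^\dag\hat A(\nu),\omega\}\Big)d\nu
\end{align*}
satisfies $\mathcal L_A[e^{-\beta H}]=0$. The channel $e^{\mathcal L_A}$ can be implemented with $\tO(\beta)$ total time of controlled evolution under $H$, $\tO(1)$ uses of a block-encoding of $A$, and $\tO(1)$ other gates. The hidden factors are polylogarithmic in $\beta$, $\|H\|$, the number of qubits, and the inverse error in diamond norm.
\end{claim}

For a state $\omega$, define the seminorm $\|A\|_\omega=\big(\int g(\nu)\Tr[\hat A(\nu)\omega\hat A(\nu)^\dag]\,d\nu\big)^{1/2}$. Since $g\leq1$ and $\int f^2=1$, Parseval's identity gives
\begin{align}\label{eq:parseval}
\|A\|_\omega^2\leq\int f(x)^2\,\Tr[A^2e^{-iHx}\omega e^{iHx}]\,dx\leq\|A\|^2
\end{align}
for every Hermitian $A$. Together with $\|C_A\|\leq\|A\|^2$, this shows that $\mathcal L_A$ has induced trace norm at most $4\|A\|^2$. A Gaussian integral gives $\|I\|_\omega^2=g_0$, where $g_0=e^{-1/4}/\sqrt2>1/2$.

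Set
\begin{align*}
\frac1\tau=\Big\lceil\frac{172}\eta\Big\rceil,\qquad N=\tau^{-2},\qquad D=n^N,\qquad t=\lceil\tau^{-4}\ln D\rceil,\qquad\beta=\tau^{-2}\ln D,\qquad M=\tau^{-4}m .
\end{align*}
As $\eta$ is constant, $t$ and $\beta$ are $O(\log n)$. If $t\geq m$, the lemma follows from Theorem~\ref{thm:mse}. Otherwise we run Algorithm~\ref{alg:gibbs}, in which each $\bar R_j$ acts on $N$ copies and $A_j=(I+\bar R_j)/2$.

\begin{algorithm}[ht]
Draw $i_1,\ldots,i_t\in[m]$ uniformly and independently\;
Use Theorem~\ref{thm:mse} to estimate $\theta_{i_1},\ldots,\theta_{i_t}$ by $y_1,\ldots,y_t$, with mean-square error $\tau^2$\;
Let $H=\frac1t\sum_a(\bar R_{i_a}-y_aI)^2$, and initialize one register to $\rho^{\otimes N}$\;
\For{$u=1,\ldots,M$}{
Draw $j_u\in[m]$ uniformly, and attach a flag qubit $\ket0$ to the register\;
Apply the channel of Claim~\ref{claim:ckg} with Hamiltonian $H\otimes I$ and jump operator $\sqrt\tau A_{j_u}\otimes X$, where $X$ flips the flag\;
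Measure the flag to obtain $F_u\in\{0,1\}$, and keep the register\;}
Put $v_j=\frac{m}{g_0\tau M}\sum_{u:\,j_u=j}F_u$, and output $\hat\theta_j=2\sqrt{\min\{v_j,1\}}-1$\;
\caption{Mean-square estimation in nearly linear time.}\label{alg:gibbs}
\end{algorithm}

\hd{Cost.}
The algorithm uses $O(\log^7t)+N=O(\log^7m)$ copies. The second step takes time $\tO(t^2s)\leq\tO(ms\log n)$. The Hamiltonian $H$ is a combination of $O(t)$ unitaries of circuit size $O(s)$, with coefficients of total magnitude at most $4$. Each jump operator is a combination of $O(1)$ such unitaries with coefficients of total magnitude at most $1$, so it has a block-encoding of size $\tO(s)$. By Claims~\ref{claim:sim} and~\ref{claim:ckg}, each of the $O(m)$ iterations takes time $\tO(\beta ts)=\tO(s\log^2n)$.

\hd{The energy stays low.}
Let $\omega_u$ be the state of the register before iteration $u$, conditioned on all earlier random choices and outcomes. Put $\xi=\frac1t\sum_a(y_a-\theta_{i_a})^2$. Then $\E\xi\leq\tau^2$ and $\Tr[H\omega_1]\leq1/N+\xi$.

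Fix the $i_a$ and $y_a$. For the jump operator $A\otimes X$, the operators in Claim~\ref{claim:ckg} are $\hat A(\nu)\otimes X$ and $C_A\otimes I$. Hence, after averaging over $j_u$ and $F_u$, one iteration acts on the register as the channel $\frac1m\sum_je^{\tau\mathcal L_{A_j}}$. This channel fixes the Gibbs state $e^{-\beta H}/\Tr[e^{-\beta H}]$.

The relative entropy of $\omega$ with respect to the Gibbs state equals $\beta\Tr[H\omega]-S(\omega)$ plus a constant, where $S(\omega)\in[0,\ln D]$ is the von Neumann entropy. By data processing, this quantity is no larger at the average of $\omega_u$ than at $\omega_1$. So the average energy of $\omega_u$ is at most $\Tr[H\omega_1]+(\ln D)/\beta$. Averaging over the $i_a$ and $y_a$ as well,
\begin{align}\label{eq:energy}
\E\,\Tr[H\omega_u]\leq3\tau^2\quad\forall\,u\in[M].
\end{align}

\hd{Low energy implies accuracy.}
Let $G_j=(\bar R_j-\theta_jI)^2$, so that $\|G_j\|\leq4$. Put $G=\frac1m\sum_jG_j$ and $\chi=\lambda_{\max}(G-\frac1t\sum_aG_{i_a})$. Symmetrization and Claim~\ref{claim:rad} give
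\begin{align*}
\E\chi\leq\frac2t\,\E\,\lambda_{\max}\Big(\sum_a\varepsilon_aG_{i_a}\Big)\leq8\sqrt{\frac{2\ln D}t}\leq12\tau^2 .
\end{align*}
Also $G_{i_a}\preceq2(\bar R_{i_a}-y_aI)^2+2(y_a-\theta_{i_a})^2I$, and therefore $G\preceq2H+(2\xi+\chi)I$. Evolution under $H$ preserves the expectation of $H$. So~\eqref{eq:parseval} and~\eqref{eq:energy} imply
\begin{align}\label{eq:accurate}
\E\,\frac1m\sum_j\|\bar R_j-\theta_jI\|_{\omega_u}^2\leq\E\big[2\Tr[H\omega_u]+2\xi+\chi\big]\leq20\tau^2 .
\end{align}

\hd{Reading the flags.}
The generator in each iteration has norm at most $4\tau\leq1$. Expanding its exponential to first order gives
\begin{align*}
\big|\Pr[F_u=1\mid j_u=j,\text{ past}]-\tau\|A_j\|_{\omega_u}^2\big|\leq16\tau^2 .
\end{align*}
Let $\mu_j=(1+\theta_j)/2$. The numbers $\|A_j\|_{\omega_u}$ and $\|\mu_jI\|_{\omega_u}=\sqrt{g_0}\,\mu_j$ are at most $1$. By the triangle inequality, they differ by at most $\frac12\|\bar R_j-\theta_jI\|_{\omega_u}$. Consequently
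\begin{align}\label{eq:flag}
\Big|\frac{\Pr[F_u=1\mid j_u=j,\text{ past}]}{g_0\tau}-\mu_j^2\Big|\leq2\|\bar R_j-\theta_jI\|_{\omega_u}+32\tau .
\end{align}
The difference between $v_j$ and the average over $u$ of the fraction in~\eqref{eq:flag} is a sum of martingale differences. Its second moment is at most $m/(g_0^2\tau^2M)\leq4\tau^2$. Combining this with~\eqref{eq:accurate} and~\eqref{eq:flag},
\begin{align*}
\E\,\frac1m\sum_j|v_j-\mu_j^2|\leq2\tau+2\sqrt{20}\,\tau+32\tau\leq43\tau .
\end{align*}
Finally, $(\sqrt a-\sqrt b)^2\leq|a-b|$ for $a,b\geq0$, so $(\hat\theta_j-\theta_j)^2\leq4|v_j-\mu_j^2|$. The mean-square error is at most $172\tau\leq\eta$. \qed

\section{Proof of Lemma~\ref{lem:signs}}\label{app:signs}
Put $L=1+\lceil\log_2m\rceil$ and $\Delta=1/(8L)$. For $0\leq i\leq L$, let $a_i=3/8+i\Delta$ and $W_i=2^{-i}m$. Given signs $b$, define
\begin{align*}
e_j=-b_j\theta_j\qquad\text{and}\qquad\Phi_i(b)=\sum_{j\in[m]}\min\big\{1,\,8^{(e_j-a_i)/\Delta}\big\}.
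\end{align*}
We start from arbitrary signs, which satisfy $\Phi_0\leq W_0$. Round $i$, for $0\leq i<L$, will turn signs with $\Phi_i\leq W_i$ into signs with $\Phi_{i+1}\leq W_{i+1}$. At the end $\Phi_L\leq1/2$, so $e_j<a_L=1/2$ for every $j$, as required.

Fix a round $i$, and note that $W_i>1/2$. Call $j$ \emph{heavy} if $e_j\geq a_i$. If $\Phi_i\leq W_i$, there are at most $W_i$ heavy indices. Put $B=\lceil2^{21}W_i\rceil\leq2^{22}W_i$.

\begin{claim}\label{claim:list}
Suppose $\Phi_i(b)\leq W_i$. Using $O(L^9)$ copies and time $\tO(\mathcal T(m,n,s))$, one can compute a list of at most $B$ indices that, with probability at least $7/8$, omits at most $W_i/32$ heavy indices.
\end{claim}

\begin{proof}
\emph{Tests.} On $N=10/\Delta^2$ copies, let $P_j$ be the spectral projector of $-b_j\bar R_j$ onto $[a_i-\Delta,\infty)$, and let $f_j=\Tr[P_j\rho^{\otimes N}]$. By~\eqref{eq:hoeffding}, a heavy index has $f_j\geq1-e^{-5}$. If $e_j=a_i-x\Delta$ with $x\geq2$, then $f_j\leq e^{-5(x-1)^2}\leq8^{-x}$. Every other index contributes at least $1/64$ to $\Phi_i$. Hence $\sum_jf_j\leq64W_i$.

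\emph{Buckets.} Form $B$ buckets with $\lceil m/B\rceil$ slots each, and place the indices in the slots by a uniformly random injection. Two given indices share a bucket with probability at most $1/B$. Call a heavy index \emph{isolated} if the values $f_{j'}$ of the other indices in its bucket sum to at most $1/20$. By Markov's inequality, a given heavy index fails to be isolated with probability at most $1280W_i/B\leq2^{-10}$. So, with probability at least $15/16$, all but $W_i/64$ heavy indices are isolated.

Add an index register of $\lceil\log_2(m+1)\rceil$ qubits in the state $\ket0$. Let $\pi_j$ exchange $\ket0$ with $\ket j$ and fix the other basis states. For a bucket $v$, let $V_v$ be the unitary that applies
\begin{align*}
P_j\otimes\pi_j+(I-P_j)\otimes I
\end{align*}
for each index $j$ of the bucket in turn. Once the index register holds $j$, the later steps act trivially. Thus it ends in $\ket j$ with exactly the probability that $P_j$ is the first to accept when the projectors of the bucket are measured in sequence. For an isolated heavy index, Claim~\ref{claim:gao} shows that this probability is at least $1-4(1/20+e^{-5})>3/4$. In particular, a bucket contains at most one isolated heavy index.

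\emph{Decoding.} Take a binary code $\mathrm{Enc}$ that maps the contents of the index register to $\{\pm1\}^\ell$, with $\ell=O(L)$, and that can be encoded, and decoded from $c_0\ell$ errors, in time $\poly(L)$. Such codes exist for an absolute constant $c_0>0$~\cite{Jus72}. For each bucket $v$ and each $u\in[\ell]$, define the reflection
\begin{align*}
R_{v,u}=V_v^\dag\Big(I\otimes\sum_x\mathrm{Enc}(x)_u\proj x\Big)V_v .
\end{align*}
Apply Corollary~\ref{cor:most} to these $B\ell$ reflections and the state $\rho^{\otimes N}\otimes\proj0$, with $\alpha=2^{-28}c_0$ and failure probability $1/16$. Decode the $\ell$ signs of each bucket, and put the result on the list if it lies in $[m]$.

If bucket $v$ contains an isolated heavy index $j$, then the expectation of $\mathrm{Enc}(j)_uR_{v,u}$ is at least $1/2$ for every $u$. Any sign that differs from $\mathrm{Enc}(j)_u$ is therefore wrong. So $j$ is listed unless its bucket has more than $c_0\ell$ wrong signs. When Corollary~\ref{cor:most} succeeds, there are at most $\alpha B/c_0\leq W_i/64$ such buckets. Altogether, with probability at least $7/8$, at most $W_i/32$ heavy indices are omitted.

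\emph{Cost.} The new instance has $m'=B\ell=O(mL)$ reflections, circuit size $s'=\tO(\lceil m/B\rceil s)$, and dimension $n'$ with $\log n'=\tO(\log n)$. Since $B=O(m)$, we have $m's'=\tO(ms)$, and hence $\mathcal T(m',n',s')=\tO(\mathcal T(m,n,s))$. The number of copies of $\rho$ is $O(N\log^7m')=O(L^9)$.
\end{proof}

In round $i$, we compute $O(\log(L/\delta))$ independent lists by Claim~\ref{claim:list}. Let $J$ be the set of indices that appear on at least half of them, so that $|J|\leq2B$. With probability at least $1-\delta/(2L)$, at least three quarters of the lists meet the guarantee of the claim. In that case, a heavy index outside $J$ is omitted by a collection of such lists that makes up at least a quarter of all the lists. By double counting, at most $W_i/8$ heavy indices lie outside $J$.

Next we replace the signs on $J$ by the output of Corollary~\ref{cor:most}, applied to $(R_j)_{j\in J}$ with $\alpha=2^{-26}$ and failure probability $\delta/(2L)$. When it succeeds, at most $2\alpha B\leq W_i/8$ of the new signs are wrong. We bound $\Phi_{i+1}$ by splitting the indices into four classes.
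\begin{itemize}
\item The indices outside $J$ that are not heavy have their terms divided by $8$, because $a_{i+1}=a_i+\Delta$. They contribute at most $W_i/8$.
\item The heavy indices outside $J$ contribute at most $W_i/8$.
\item The indices in $J$ with wrong signs contribute at most $W_i/8$.
\item The other indices in $J$ have $e_j<1/4\leq a_{i+1}-L\Delta$. They contribute at most $8^{-L}m\leq W_i/8$.
\end{itemize}
Hence $\Phi_{i+1}\leq W_i/2=W_{i+1}$. By a union bound, all $L$ rounds succeed with probability at least $1-\delta$. Each round uses $O(L^9\log(L/\delta))$ copies and time $\tO(\mathcal T(m,n,s))$, which gives the stated totals. \qed

\end{document}
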